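# A diffeomorphism invariant logarithmic Dirac operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed oriented manifold we construct a Dirac type operator with compact resolvent that has bounded commutators with all smooth functions and all orientation preserving diffeomorphisms. It represents the K-homology class of the signature operator and is independent of the Riemannian metric up to bounded perturbation. Its eigenvalues grow logarithmically, which is optimal. We also determine how far logarithmic summability reaches. On a unital Kirchberg algebra every K-homology class has a Li-summable representative, and we describe all spectra that occur. In contrast, there is a type I $C^*$-algebra with a class that is not θ-summable over any dense subalgebra.

**Contents.** Introduction · 1. Preliminaries · 2. The logarithmic Dirac symbol · 3. Analysis of the operator · 4. Purely infinite algebras · 5. Examples

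## Introduction

A Dirac operator depends on a metric, and it commutes with a diffeomorphism up to bounded error only if that diffeomorphism is an isometry. This is the basic difficulty in treating general group actions and foliations as noncommutative manifolds. It cannot be removed within finite summability, because a finitely summable spectral triple produces a trace [Co2], and most crossed products have none.

Gerontogiannis and Mesland [GM] showed that operators of logarithmic order escape this obstruction. Their logarithmic Dirichlet Laplacian $\Delta$ exists on every Ahlfors regular space, is Li-summable, and has bounded commutators with Kleinian groups acting on their limit sets. However, $\Delta$ is positive, so its K-homology class vanishes, and the actions considered in [GM] are conformal. We ask which index theory logarithmic operators can carry, and for which dynamics.

The oldest test case is the action of the full group $\mathrm{Diff}^+(M)$ of orientation preserving diffeomorphisms of a closed oriented manifold $M$. Connes [Co1] and Hilsum–Skandalis [HS] constructed its transverse fundamental class in cyclic cohomology and in bounded KK-theory. Connes and Moscovici [CM1] obtained a spectral triple, but only after replacing $M$ by the noncompact bundle of all metrics over $M$. On $M$ itself they constructed twisted triples in the one-dimensional and conformal cases [CM2]. The logarithmic dampening of Goffeng–Mesland–Rennie [GMR] turns these into ordinary triples; see also [MS, MR].

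We treat all diffeomorphisms in all dimensions. Below, $\lambda_k(D)$ is the $k$-th eigenvalue of $|D|$.

**Theorem A** (see Theorems 3.2, 3.3 and 3.4). *Let $M$ be a closed oriented manifold of positive dimension. There is a spectral triple*
$$\big(C^\infty(M)\rtimes_{\rm alg}\mathrm{Diff}^+(M),\,H,\,D\big)$$
*with the following properties.*

1. *Its restriction to $C(M)$ represents the class of the signature operator.*
2. *One has $\lambda_k(D)\simeq\log k$ for large $k$, and no spectral triple over this algebra has faster eigenvalue growth.*
3. *The representation on $H$ is canonical. The operator $D$ is built from a Riemannian metric, and another metric changes it by a bounded operator.*

The same holds for every Dirac operator associated with the oriented orthonormal frame bundle. The construction is local, so it also gives Li-summable transverse geometries for all transversally oriented foliations of closed manifolds (Corollary 5.1).

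We use three known devices: Connes' bundle of metrics, Kasparov's Dirac and dual Dirac operators on its fibres [Ka], and symbols of type $(\rho,\delta)$, whose relevance here goes back to [HS]. The new step is to make the fibre operator logarithmic and to cut off the horizontal symbol at fibre energy $\kappa\log|\xi|$, with $\kappa$ small. A change of frame moves this cut-off by $O(1/\log|\xi|)$, which exactly compensates the size of the symbol. At the same time, vectors below the cut-off lose only a small power of $|\xi|$ when differentiated along the structure group, so a pseudo-differential calculus is available.

In Section 4 we turn to arbitrary classes. Summable representatives are known for Cuntz–Krieger and graph algebras [GoM, Cr, GGM], boundaries of hyperbolic groups [EN] and Ruelle algebras [Ge], in each case through the special structure of the algebra. For Kirchberg algebras, with no UCT assumption, there is a complete answer.

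**Theorem B** (see Theorem 4.2). *Let $A$ be a unital Kirchberg algebra, let $x\in K^j(A)$, and let $(\lambda_k)$ be a positive nondecreasing unbounded sequence. Then $x$ is represented by a spectral triple over a dense subalgebra with $\lambda_k(D)=\lambda_k+O(1)$ if and only if*
$$\sup_k\,(\lambda_{2k}-\lambda_k)<\infty .$$

Thus the logarithmic growth found in [GM] is always attainable on these algebras and can never be exceeded. For general algebras, summability can fail altogether.

**Theorem C** (see Theorem 5.3). *There is a separable unital type I $C^*$-algebra with a K-homology class that is not represented by a θ-summable spectral triple over any dense subalgebra.*

Two limitations should be stated. In Theorem A we identify the class after restriction to $C(M)$, and we do not compare it with the equivariant class of [HS]. In Theorem B the dense subalgebra depends on the class and is not geometric. For boundaries of hyperbolic groups, Subsection 5.2 gives a geometric triple built directly from $\Delta$.

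## 1. Preliminaries

We write $F\lesssim G$ if $F\le CG$ for a constant $C$, and $F\simeq G$ if also $G\lesssim F$. Hilbert spaces are complex and separable. We put $\langle\xi\rangle=(2+|\xi|^2)^{1/2}$ and $\{a,b\}=ab+ba$. We fix a smooth function $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

### 1.1. Spectral triples

A *spectral triple* $(\mathcal A,H,D)$ consists of a $*$-algebra represented on $H$ and a self-adjoint operator $D$ with compact resolvent, such that every $a\in\mathcal A$ preserves $\operatorname{Dom}D$ and $[D,a]$ is bounded. Representations of unital algebras are unital unless stated otherwise. The triple is *Li-summable* if $e^{-t|D|}$ is trace class for some $t>0$. It is *θ-summable* if $e^{-tD^2}$ is trace class for some $t>0$.

The next lemma is an elementary form of an obstruction of Voiculescu [V2].

**Lemma 1.1.** *Let $D$ have compact resolvent. Let $s_1,s_2$ be isometries with orthogonal ranges that preserve $\operatorname{Dom}D$ and have bounded commutators with $D$. Then $\lambda_{2k}(D)\le\lambda_k(D)+C$. In particular, $\lambda_k(D)\lesssim\log k$ for $k\geq2$.*

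*Proof.* Let $W$ be spanned by the first $k$ eigenvectors. The space $s_1W\oplus s_2W$ has dimension $2k$, and its elements satisfy $\|Du\|\le(\lambda_k(D)+C)\|u\|$. Apply the min-max principle. ∎

For a function $F$ on $\mathbb R$ with $F'(x)=\int e^{i\tau x}m(\tau)\,d\tau$, put $[F]=\|m\|_{L^1}$. This is finite when $F'\in H^1(\mathbb R)$. The formula $F(x)=F(0)+\int (i\tau)^{-1}(e^{i\tau x}-1)m(\tau)\,d\tau$ and Duhamel's identity give the following standard estimates.

**Lemma 1.2.** *Let $Q_1,Q_2,D$ be self-adjoint.*

1. *If a bounded operator $a$ maps $\operatorname{Dom}Q_2$ into $\operatorname{Dom}Q_1$, then $\|F(Q_1)a-aF(Q_2)\|\le[F]\,\|Q_1a-aQ_2\|$.*
2. *If $h$ is bounded and self-adjoint, preserves $\operatorname{Dom}D$ and has bounded commutator with $D$, then so does $F(h)$, and $\|[D,F(h)]\|\le[F]\,\|[D,h]\|$.*

The lemma applies to the even function $\log(2+x^2)$ and to the odd function
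$$f(x)=x\langle x\rangle^{-1}\log(2+x^2).$$

### 1.2. Operator valued symbols

Let $\mathcal H$ be a Hilbert space. For a smooth amplitude $p(x,y,\xi)\in\mathbb B(\mathcal H)$, let $\operatorname{Op}(p)$ be the operator on $L^2(\mathbb R^n,\mathcal H)$ with kernel $(2\pi)^{-n}\int e^{i(x-y)\cdot\xi}p\,d\xi$. We write $p\in\mathsf S^m$ if
$$\|\partial_{x,y}^\alpha\partial_\xi^\gamma p\|\lesssim\langle\xi\rangle^{m+|\alpha|/5-4|\gamma|/5}\qquad\text{for all }\alpha,\gamma .$$
We use three facts from the calculus of type $(4/5,1/5)$, which holds for Hilbert space valued symbols [CV], [Hö, Chapter 18]. All bounds depend on finitely many seminorms.

- **(Ψ1)** If $p\in\mathsf S^0$, then $\operatorname{Op}(p)$ is bounded.
- **(Ψ2)** If $p\in\mathsf S^m$, then $\operatorname{Op}(p)-\operatorname{Op}(p(x,x,\xi))\in\operatorname{Op}(\mathsf S^{m-3/5})$.
- **(Ψ3)** If $p\in\mathsf S^m$ and $q\in\mathsf S^{m'}$ do not depend on $y$, then $\operatorname{Op}(p)\operatorname{Op}(q)-\operatorname{Op}(pq)\in\operatorname{Op}(\mathsf S^{m+m'-3/5})$.

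We call $p$ *tame* if
$$\|\partial_{x,y}^\alpha\partial_\xi^\gamma p\|\lesssim\langle\xi\rangle^{(1+|\alpha|+|\gamma|)/10-|\gamma|}\qquad\text{for all }\alpha,\gamma .$$
A tame amplitude lies in $\mathsf S^{1/10}$. Moreover, its derivatives with $(\alpha,\gamma)\neq0$ already satisfy the estimates of $\mathsf S^0$. Hence (Ψ1) and (Ψ2) give the following.

**Lemma 1.3.** *If $p$ is tame and $\sup_{x,\xi}\|p(x,x,\xi)\|<\infty$, then $\operatorname{Op}(p)$ is bounded.*

## 2. The logarithmic Dirac symbol

Let $G=GL_n^+(\mathbb R)$ and $K=SO(n)$. Fix a finite-dimensional unitary $K$-module $S$ with a $K$-equivariant linear map $c:\mathbb R^n\to\operatorname{End}S$ such that $c(\xi)^*=c(\xi)$ and $c(\xi)^2=|\xi|^2$. The module is either ungraded, or graded with $c$ odd. The signature operator corresponds to the usual choice of $S$ inside $\Lambda^*\mathbb C^n$.

### 2.1. The fibre operator

The space $Z=G/K$ of inner products is a symmetric space of nonpositive curvature. Its points are $e^YK$ with $Y$ a symmetric matrix. The distance from $e^YK$ to the base point $o$ is $\rho=\|Y\|_{\rm HS}$.

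We smooth $\rho$ by putting
$$R(z)=1+\int_G\varphi(g)\,d(go,z)\,dg,$$
where $\varphi\in C_c^\infty(G)$ is a bi-$K$-invariant probability density. Then $R\geq1$ is smooth, $K$-invariant and $1$-Lipschitz, and $R-\rho$ is bounded. All derivatives of $R$ of positive order along the left action of $G$ are bounded, since they fall on $\varphi$.

Let $\mathcal S=G\times_KS$ with its canonical connection, and put
$$\mathcal H=L^2(Z,\Lambda^*T^*Z\otimes\mathcal S).$$
This space carries a unitary representation $\pi$ of $G$. Let $\varepsilon$ be the parity of forms, and define
$$Q=d_{\mathcal S}+d_{\mathcal S}^*,\qquad L=\log(2+Q^2),\qquad V=\operatorname{ext}(\rho\,d\rho)+\operatorname{int}(\rho\,d\rho).$$
The operator $Q$ is $G$-invariant and $V^2=\rho^2$. The *fibre operator* is
$$\Sigma=f(Q)+V .$$

The section $Y\mapsto e^Y$ trivialises $\mathcal S$ in a $K$-equivariant way. Hence $\mathcal H=\mathcal H_0\otimes S$ with $\mathcal H_0=L^2(Z,\Lambda^*T^*Z)$. We write $Q_0$ and $\Sigma_0$ for the untwisted operators on $\mathcal H_0$. In this trivialisation, for $s\in[0,1]$ and $\xi\ne0$, define the self-adjoint unitary bundle map
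$$b_s(\xi)=\varepsilon\otimes c\big(e^{sY}\xi/|e^{sY}\xi|\big).$$
At the point $hK$ and in the frame $h$, the map $b_1(\xi)$ is $\varepsilon\otimes c(h^T\xi/|h^T\xi|)$. Therefore
$$\pi(g)^{-1}b_s(\xi)\pi(g)=b_s(g^T\xi)\qquad\text{if } g\in K\text{, or if } s=1\text{ and }g\in G. \tag{2.1}$$

**Lemma 2.1.**

1. *The operator $Q-Q_0\otimes1$ is bounded, and $\{Q,b_s(\xi)\}$ is bounded uniformly in $s$ and $\xi$.*
2. *Let $\chi_1,\chi_2$ be smooth and supported in $[0,2]$, and let $X$ be an element of degree $j$ of the enveloping algebra of $G$. For $t\ge1/2$,*
$$\|\pi(X)\chi_1(R/t)\chi_2(L/t)\|\lesssim e^{5jt}.$$

*Proof.* (1) The operator $\operatorname{ad}Y$ is self-adjoint for the Hilbert–Schmidt product. For a symmetric matrix $W$, the symmetric and antisymmetric parts of $e^{-Y}de^Y(W)$ are
$$\frac{\sinh\operatorname{ad}Y}{\operatorname{ad}Y}W\qquad\text{and}\qquad-\frac{\cosh\operatorname{ad}Y-1}{\operatorname{ad}Y}W .$$
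The norm of the first is the Riemannian length of $W$, and the second is the connection form. Since $\cosh x-1\le|\sinh x|$, the connection form is bounded. This proves the first claim.

The derivative of $e^{sY}\xi/|e^{sY}\xi|$ in the direction $W$ is at most
$$\|de^{sY}(W)e^{-sY}\|=\Big\|\frac{e^{s\operatorname{ad}Y}-1}{\operatorname{ad}Y}W\Big\| .$$
Since $|e^{sx}-1|\le2|\sinh x|$, the map $b_s(\xi)$ has uniformly bounded covariant derivative. It anticommutes with the principal symbol of $Q$, which gives the second claim.

(2) View sections as functions on $G$. A left derivative at $h$ is a right derivative transformed by $\operatorname{Ad}h^{-1}$, and $\|\operatorname{Ad}h^{-1}\|\le e^{2\rho(hK)}$. This factor is $O(e^{4t})$ on the support of $\chi_1(R/t)$. By ellipticity and homogeneity, right derivatives of $u$ of order at most $j$ are bounded in $L^2$ by a multiple of $\|\langle Q\rangle^ju\|$. Finally, $\langle Q\rangle\le e^t$ on the range of $\chi_2(L/t)$. Leibniz' rule and the bounds on the left derivatives of $R$ finish the proof. ∎

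Write $\|u\|_1=\|Lu\|+\|Ru\|$.

**Proposition 2.2.** *The operator $\Sigma$ is $K$-invariant and essentially self-adjoint on smooth compactly supported sections. Moreover:*

1. $\|\Sigma u\|+\|u\|\simeq\|u\|_1$;
2. *the spectral projection $1_{|\Sigma|\le\lambda}$ has rank at most $Ce^{C\lambda}$;*
3. *$\|\pi(g)^{-1}\Sigma\pi(g)-\Sigma\|\le d(o,go)$ for $g\in G$;*
4. *$\Sigma-\Sigma_0\otimes1$ is bounded, and the index of $\Sigma_0$ in the representation ring of $K$ is $1$.*

*Proof.* By Lemma 1.2, the commutator of $f(Q)$ with a Lipschitz function is bounded by a multiple of the Lipschitz constant. For unbounded functions this follows by truncation.

Suppose $\Sigma^*u=\pm iu$. Then $u_j=\chi(R/j)u$ lies in $\operatorname{Dom}f(Q)$ and $(f(Q)+V\mp i)u_j\to0$. Pairing with $u_j$ and taking imaginary parts gives $u=0$. So $\Sigma$ is essentially self-adjoint.

(1) The anticommutator $\{Q,V\}$ is a bundle map that is linear in the Hessian of $\rho^2/2$. As the curvature is bounded and nonpositive, it is $O(R)$. Thus $v=R^{-1}V$ and $\{Q,v\}$ are bounded. By Lemma 1.2, so is $\{f(Q),v\}$. From
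$$\{f(Q),V\}=\{f(Q),v\}R-v[f(Q),R]$$
we obtain
$$\Big|\,\|\Sigma u\|^2-\|f(Q)u\|^2-\|\rho u\|^2\Big|\lesssim\|u\|\,\|Ru\| .$$
Since $L-|f(Q)|$ and $R-\rho$ are bounded, (1) follows.

(2) Let $\lambda\ge1$. By (1), there is $\lambda'\simeq\lambda$ such that $E=1_{R\le\lambda'}1_{L\le\lambda'}$ satisfies $\|Eu\|\ge\|u\|/2$ on the range of $1_{|\Sigma|\le\lambda}$. The rank is therefore at most $4\|E\|_{\rm HS}^2$. The set $\{R\le\lambda'\}$ has volume at most $Ce^{C\lambda'}$. By the Sobolev embedding, the kernel of $1_{L\le\lambda'}$ on the diagonal obeys a bound of the same form. This proves (2).

(3) The gradient of $\rho^2/2$ at $z$ is $-\exp_z^{-1}(o)$, and $\exp_z^{-1}$ is $1$-Lipschitz in nonpositive curvature.

(4) The first claim follows from Lemmas 2.1(1) and 1.2. For the second, replace $f(x)$ by $(1-\tau)f(x)+\tau x$ with $\tau\in[0,1]$. The lower bound in (1) holds uniformly in $\tau$, so the resolvents map the unit ball into a fixed compact set. They are strongly continuous, because the operators are continuous on a common core. Hence they are norm continuous, and the index is constant.

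At $\tau=1$ we obtain the Witten operator $Q_0+V$ of the function $\rho^2/2$. It represents the restriction to $K$ of Kasparov's element $\gamma$, and this restriction is $1$; see [Ka, §5] and [Co3, IV.9.α]. ∎

### 2.2. The horizontal symbol

For a small constant $\kappa>0$ put
$$t=t(\xi)=\kappa\log(2+|\xi|^2),\qquad\chi_R=\chi(R/t),\qquad\chi_L=\chi(L/t),$$
and define
$$\beta_s(\xi)=t\,\chi_R\,\chi_L\,\chi_R\,b_s(\xi)\,\chi_L\,\chi_R .$$
This operator is self-adjoint and has norm at most $t$. Since $R\ge1$, it vanishes when $t\le1/2$, and in particular near $\xi=0$.

**Proposition 2.3.** *One can fix $\kappa>0$ and $\theta_0>0$ so that the following hold uniformly in $s\in[0,1]$ and $\xi\neq0$.*

1. *If $X,X'$ are elements of degrees $j,j'$ of the enveloping algebra of $G$, then*
$$\|\pi(X)\,\partial_\xi^\gamma\beta_s(\xi)\,\pi(X')\|\lesssim\langle\xi\rangle^{(1+j+j'+|\gamma|)/10-|\gamma|}.$$
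2. $\|(\beta_s(\xi)-t\,b_s(\xi))u\|\lesssim\|u\|_1$.
3. *For $0<\theta\le\theta_0$,*
$$\|u\|_1+\theta t\|u\|\lesssim\|(\Sigma+\theta\beta_s(\xi))u\|+\|u\| .$$
4. *The operator $\pi(g)\beta_s(g^T\xi)\pi(g)^{-1}-\beta_s(\xi)$ vanishes for $g\in K$. If $s=1$, it is bounded uniformly in $\xi$ and in $g$ in a compact subset of $G$.*

*Proof.* (1) Each $\xi$-derivative of $t$ or of a cut-off gains a factor $\langle\xi\rangle^{-1}$ and produces a cut-off of the same kind. The matrix $e^{sY}$ has condition number at most $e^{2\rho}$, so
$$\|\chi_R\,\partial_\xi^\gamma b_s\|\lesssim e^{4|\gamma|t}\langle\xi\rangle^{-|\gamma|}.$$
Apply Lemma 2.1(2) to the two leftmost factors, and its adjoint to the two rightmost factors. Since $e^t=\langle\xi\rangle^{2\kappa}$, the estimate holds with $\kappa=1/100$.

(2) The cut-offs are contractions, and
$$\|(1-\chi_R)u\|\le\|Ru\|/t,\qquad\|(1-\chi_L)u\|\le\|Lu\|/t .$$
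Removing the five cut-offs one at a time gives
$$\|(\beta_s-tb_s)u\|\lesssim\|u\|_1+\|b_su\|_1 .$$
The map $b_s$ commutes with $R$, and $[L,b_s]$ is bounded by Lemmas 2.1(1) and 1.2. Hence $\|b_su\|_1\lesssim\|u\|_1$.

(3) The map $b_s$ anticommutes with $V$, and $\{f(Q),b_s\}$ is bounded. Therefore
$$\|(\Sigma+\theta tb_s)u\|^2\ge\|\Sigma u\|^2+(\theta^2t^2-C\theta t)\|u\|^2 .$$
With Proposition 2.2(1), this proves (3) with $tb_s$ in place of $\beta_s$, with a constant independent of $\theta$. By (2), the error is absorbed when $\theta$ is small.

(4) For $g\in K$, use (2.1) and the $K$-invariance of $R$, $L$ and $t$. Now let $s=1$. Conjugation by $\pi(g)$ fixes $L$, changes $R$ by a bounded function, and carries $b_1(g^T\xi)$ to $b_1(\xi)$. Also, $t(g^T\xi)-t(\xi)$ is bounded. So each of the five cut-offs changes by $O(1/t)$ in norm, and the prefactor $t$ changes by $O(1)$. The total change is $O(1)$. ∎

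## 3. Analysis of the operator

Let $M$ be a closed oriented $n$-manifold, and let $\mathcal P$ be its principal $G$-bundle of positively oriented frames $e:\mathbb R^n\to T_xM$. Let $H$ be the Hilbert space of square integrable half-densities with values in $\mathcal P\times_G\mathcal H$.

Elements of $H$ are sections of a finite rank bundle over the bundle of metrics $\mathcal P/K$. We denote the smooth compactly supported ones by $\mathcal C$. If $S$ is graded, we grade $H$ by the product of $\varepsilon$ and the grading of $S$.

An orientation preserving diffeomorphism $\phi:W\to W'$ between open subsets of $M$ acts on frames and on half-densities. It therefore induces a unitary $U_\phi$ from the sections over $W$ to the sections over $W'$. The operators $U_\phi a$, with $a\in C_c^\infty(W)$, span a $*$-algebra $\mathcal A_M$ that preserves $\mathcal C$. It contains the image of $C^\infty(M)\rtimes_{\rm alg}\mathrm{Diff}^+(M)$. No metric has been used so far.

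### 3.1. Definition and commutators

A *framed chart* is an oriented chart with a frame field $e(x)\in G$ that extends smoothly to $\mathbb R^n$ and is constant outside a compact set. It identifies sections with $\mathcal H$-valued functions. In such a chart put
$$B^s_e=\operatorname{Op}\Big(\tfrac12\beta_s(e(x)^T\xi)+\tfrac12\beta_s(e(y)^T\xi)\Big).$$
This operator is symmetric. By Proposition 2.3(1) its amplitude is tame, so it differs from $\operatorname{Op}(\beta_s(e(x)^T\xi))$ by a bounded operator.

Between two framed charts with frames $e$ and $e'$, a local diffeomorphism acts by
$$(U_\phi u)(\phi(x))=\det\phi'(x)^{-1/2}\,\pi(g(x))^{-1}u(x),\qquad\phi'(x)e(x)g(x)=e'(\phi(x)).$$

**Lemma 3.1.** *Let $T=U_\phi a$. Suppose that $s=1$, or that $g$ takes values in $K$. Then $\Sigma T-T\Sigma$ and $B^s_{e'}T-TB^s_e$ are bounded.*

*Proof.* The first claim is Proposition 2.2(3). For the second, a partition of unity lets us assume that $W$ is small enough to write
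$$\phi(x)-\phi(y)=J(x,y)(x-y),$$
with $J$ smooth and invertible and $J(x,x)=\phi'(x)$.

Choose $a'\in C_c^\infty(W)$ equal to $1$ near the support of $a$. By Lemma 1.3, terms with disjointly supported cut-offs on the two sides of $B^s_e$ or $B^s_{e'}$ are bounded. So it suffices to bound
$$a'U_\phi^{-1}B^s_{e'}U_\phi a-aB^s_ea'. \tag{3.1}$$
Substitute $\xi=J(x,y)^T\eta$ in the kernel of the first term. Modulo a bounded operator, this term has amplitude
$$a'(x)a(y)\,\frac{(\det\phi'(x)\det\phi'(y))^{1/2}}{\det J(x,y)}\;\pi(g(x))\,\beta_s\big(e'(\phi(x))^TJ(x,y)^{-T}\xi\big)\,\pi(g(y))^{-1}.$$
A derivative of $\pi(g(x))$ or of $\pi(g(y))^{-1}$ puts a generator of $G$ next to $\beta_s$. Hence the amplitude is tame by Proposition 2.3(1).

On the diagonal, the amplitude of (3.1) is
$$a\,\big(\pi(g)\beta_s(g^Te^T\xi)\pi(g)^{-1}-\beta_s(e^T\xi)\big).$$
This is bounded by Proposition 2.3(4). Lemma 1.3 completes the proof. ∎

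Now choose a Riemannian metric, a finite atlas with orthonormal frames $e_i$, and real smooth functions $\psi_i$ subordinate to the atlas with $\sum\psi_i^2=1$. Since $\Sigma$ is $K$-invariant, it acts fibrewise on $H$ through the orthonormal frames. For $s\in[0,1]$ and $0<\theta\le\theta_0$, define on $\mathcal C$
$$D_{s,\theta}=\Sigma+\theta B^s,\qquad B^s=\sum_i\psi_iB^s_{e_i}\psi_i .$$
We use the same letters for the closures. The *logarithmic Dirac operator* is $D=D_{1,\theta_0}$.

Apply Lemma 3.1 to the transition maps of the atlas, for which $g$ takes values in $K$. It shows that in the $i$-th chart, after compactly supported cut-offs,
$$D_{s,\theta}\equiv\Sigma+\theta B^s_{e_i}\quad\text{modulo bounded operators.} \tag{3.2}$$
The same lemma shows that $[D_{s,\theta},a]$ is bounded for $a\in C^\infty(M)$.

**Theorem 3.2.** *Every $T\in\mathcal A_M$ preserves $\operatorname{Dom}D$, and $[D,T]$ is bounded. Other choices of metric, atlas and partition of unity change $D$ by a bounded operator.*

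*Proof.* By a partition of unity we may assume that $T=U_\phi a$ maps one chart of the atlas into another. Then (3.2) and Lemma 3.1 with $s=1$ show that $[D,T]$ is bounded on $\mathcal C$. Since $T$ preserves the core $\mathcal C$, the first claim follows. For the second, apply Lemma 3.1 with $s=1$ to the identity map of $M$, written in framed charts belonging to the two sets of choices. ∎

### 3.2. The resolvent

**Theorem 3.3.** *Each $D_{s,\theta}$ is self-adjoint with compact resolvent. The resolvent is norm continuous in $(s,\theta)$, and $\Sigma$ is bounded relative to $D_{s,\theta}$. Moreover, $\lambda_k(D)\simeq\log k$ for large $k$. Every spectral triple over $C^\infty(M)\rtimes_{\rm alg}\mathrm{Diff}^+(M)$ has eigenvalues $O(\log k)$.*

*Proof.* In the $i$-th chart put $p=\beta_s(e_i(x)^T\xi)$. For real $\nu$ with $|\nu|\ge1$, put
$$r_i=(\Sigma+\theta p+i\nu)^{-1}.$$
Derivatives of $r_i$ are sums of products $r_i(\partial p)r_i\cdots(\partial p)r_i$, in which every copy of $p$ is differentiated. Hence the symbols $\nu r_i$ form a bounded subset of $\mathsf S^0$. By Proposition 2.3(3), $\Sigma r_i$ and $t\,r_i$ also lie in $\mathsf S^0$.

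Let $\Lambda=1+|\Sigma|+t(-i\partial)$ on $L^2(\mathbb R^n,\mathcal H)$. By (Ψ1) and (Ψ3), the operator $\Lambda\operatorname{Op}(r_i)$ is bounded, and
$$(\Sigma+\theta\operatorname{Op}(p)+i\nu)\operatorname{Op}(r_i)=1+O(|\nu|^{-1}).$$

The symbol $p/(1+t)$ is tame and bounded, so $B^s_{e_i}\Lambda^{-1}$ is bounded. Smooth compactly supported sections form a core for $\Lambda$. Consequently
$$E=\sum_i\psi_i\operatorname{Op}(r_i)\psi_i$$
maps $H$ into $\operatorname{Dom}D_{s,\theta}$. The bounded errors in (3.2) are composed with $\operatorname{Op}(r_i)=O(|\nu|^{-1})$, so
$$(D_{s,\theta}+i\nu)E=1+O(|\nu|^{-1}).$$
For large $|\nu|$ of either sign, $D_{s,\theta}+i\nu$ is therefore surjective. Thus $D_{s,\theta}$ is self-adjoint, and
$$(D_{s,\theta}+i\nu)^{-1}=\sum_i\psi_i\Lambda^{-1}Y_i \tag{3.3}$$
with operators $Y_i$ that are bounded locally uniformly in $(s,\theta)$. In particular, $\Sigma$ is relatively bounded.

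The operator $\psi_i\Lambda^{-1}$ is within $C/\lambda$ of
$$\psi_i\Lambda^{-1}\,1_{|\Sigma|\le\lambda}\,1_{t(-i\partial)\le\lambda}.$$
By Proposition 2.2(2), the latter has Hilbert–Schmidt norm at most $Ce^{C\lambda}$. So (3.3) is within $C/\lambda$ of an operator of rank at most $Ce^{C\lambda}$. This proves compactness and the bound $\lambda_k(D)\gtrsim\log k$ for large $k$.

By (3.3), the resolvents map the unit ball into a fixed compact set, locally uniformly in the parameters. The operators depend continuously on $(s,\theta)$ on the common core $\mathcal C$. As in Proposition 2.2(4), the resolvents are norm continuous.

For the upper bound, take a smooth partition $\sum\varphi_i^2=1$ with supports in coordinate balls. Choose $g_{i1},g_{i2}\in\mathrm{Diff}^+(M)$ that move these supports onto pairwise disjoint sets. The elements
$$s_l=\sum_iU_{g_{il}}\varphi_i,\qquad l=1,2,$$
of the algebraic crossed product satisfy $s_l^*s_m=\delta_{lm}$. Lemma 1.1 now applies to every spectral triple over this algebra, and in particular to $D$. ∎

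### 3.3. The K-homology class

Let $\mathsf D_S$ be the Dirac operator on the bundle $S_M$ associated with $S$.

**Theorem 3.4.** *The triple $(C^\infty(M),H,D)$ represents $[\mathsf D_S]\in K^*(C(M))$.*

*Proof.* By Theorem 3.3, the operators $D_{s,\theta}$ have norm continuous compact resolvents. Their commutators with smooth functions are locally uniformly bounded and strongly continuous in the parameters. So they all define the same class. By Proposition 2.2(4), this class is represented by
$$D'=\Sigma_0\otimes1+\theta B^0$$
for any $0<\theta\le\theta_0$. We write $\Sigma_0$ for $\Sigma_0\otimes1$.

Let $\mathcal E$ be the Hilbert $C(M)$-module associated with the orthonormal frame bundle and the $K$-module $\mathcal H_0$. Then
$$H=\mathcal E\otimes_{C(M)}L^2(M,S_M).$$
By Proposition 2.2(4), the cycle $(\mathcal E,\Sigma_0)$ represents $1\in KK(C(M),C(M))$.

The operator $\theta\kappa f(\mathsf D_S)$ has the same sign as $\mathsf D_S$, so it represents $[\mathsf D_S]$. It is a pseudo-differential operator with symbol $\theta\,t(\xi)c(\xi)/\langle\xi\rangle$, modulo negative order. We show that $D'$ represents the Kasparov product of these two cycles.

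Define $B'$ in the same way as $B^0$, with $\beta_0(\xi)$ replaced by
$$t(\xi)\,\varepsilon\otimes c(\xi)/\langle\xi\rangle .$$
Then $B'$ anticommutes exactly with $\Sigma_0$. In each chart, the amplitude of $(B^0-B')(\Sigma_0+i)^{-1}$ is tame, and it is bounded by Proposition 2.3(2). Lemma 1.3 gives
$$\|(B^0-B')u\|\le C(\|\Sigma_0u\|+\|u\|). \tag{3.4}$$

By Kucerovsky's criterion [Ku, Theorem 13], it suffices to check three conditions.

*Connection.* For homogeneous $\eta$ in a dense subset of $\mathcal E$, the map $T_\eta v=\eta\otimes v$ must intertwine $D'$ and $(-1)^{\deg\eta}\theta\kappa f(\mathsf D_S)$ up to a bounded operator. Take $\eta$ to be a smooth section of the finite rank bundle associated with a spectral subspace $\{|\Sigma_0|\le\lambda\}$. Then $\Sigma_0T_\eta$ is bounded, and so is $(B^0-B')T_\eta$ by (3.4). Finally,
$$B'T_\eta-(-1)^{\deg\eta}\,T_\eta\,\kappa f(\mathsf D_S)$$
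is a pseudo-differential operator of negative order between finite rank bundles, hence bounded.

*Domain.* We need $\operatorname{Dom}D'\subset\operatorname{Dom}\Sigma_0$. This is part of Theorem 3.3.

*Positivity.* We need $\operatorname{Re}\langle\Sigma_0u,D'u\rangle\ge-C\|u\|^2$. On the core $\mathcal C$, the anticommutation relation and (3.4) give
$$\operatorname{Re}\langle\Sigma_0u,D'u\rangle\ge\|\Sigma_0u\|^2-C\theta\,\|\Sigma_0u\|\,(\|\Sigma_0u\|+\|u\|).$$
This has the required form when $\theta$ is small.

Hence $[D]=1\otimes_{C(M)}[\mathsf D_S]=[\mathsf D_S]$. ∎

This completes the proof of Theorem A.

**Remark 3.5.** The proofs are unchanged if $G$ and $K$ are replaced by their spin double covers. On a closed spin manifold one obtains a representative of the spin Dirac class, which has bounded commutators with all diffeomorphisms equipped with a lift to the spin structure.

## 4. Purely infinite algebras

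A *Kirchberg algebra* is a separable, nuclear, simple and purely infinite $C^*$-algebra. We use two theorems.

- **Kumjian–Pimsner** [Km, Pi]. Let $B$ be unital, separable and nuclear. Let $\varrho$ be a faithful unital representation of $B$ on $H_\varrho$ whose image contains no nonzero compact operator. Let $\mathcal T$ be the universal unital $C^*$-algebra generated by a unital copy of $B$ and elements $S_\xi$, linear in $\xi\in H_\varrho$, with
$$S_\xi^*S_\eta=\langle\xi,\eta\rangle1,\qquad bS_\xi=S_{\varrho(b)\xi}.$$
Then $\mathcal T$ is a Kirchberg algebra, and $B\hookrightarrow\mathcal T$ is a KK-equivalence.
- **Kirchberg–Phillips** [Ph]. A KK-equivalence between unital Kirchberg algebras that preserves the class of the unit is induced by an isomorphism.

For graph algebras, statements like the next one appear in [GoM, Cr].

**Proposition 4.1.** *Let $A$ be a unital Kirchberg algebra and $x\in K^j(A)$. Then $x$ is represented by a Fredholm module $(H,F)$ with $H$ infinite-dimensional, $F=F^*=F^3$ and $\ker F$ finite-dimensional, such that $[F,a]$ has finite rank for all $a$ in a dense $*$-subalgebra.*

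*Proof.* Represent $x$ by $(\pi,H,F)$ with $F=F^*=F^{-1}$ and $H$ infinite-dimensional. We allow $p=\pi(1)$ to be a projection of finite corank. Let $\mathbb K$ be the compact operators on $pH$; if $j=0$, take only the even ones. Put
$$B=\big\{(a,g)\in A\oplus C([0,1],\mathbb B(pH)):\ g(0)=\pi(a),\ g(s)-\pi(a)\in\mathbb K\text{ for all }s\big\}.$$
This is an extension of $A$ by $C_0((0,1],\mathbb K)$, so it is separable and nuclear. The inclusion $\iota:A\to B$ by constant paths is a unital homotopy equivalence. With $\pi_1(a,g)=g(1)$, the Fredholm module $(\pi_1,H,F)$ over $B$ pulls back to $x$.

The elements $b\in B$ for which $[F,\pi_1(b)]$ has finite rank are dense. Indeed, let $y=g(1)$ and $y'=\frac12p(y+FyF)p$. Then $[F,y']$ has finite rank and $y-y'\in\mathbb K$. Choose a finite rank $y''\in\mathbb K$ close to $y-y'$, and replace $g(s)$ by $g(s)+s(y'+y''-y)$.

Form the algebra $\mathcal T$ from $B$, and put
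$$\widehat H=\bigoplus_{m\ge0}H_\varrho^{\otimes m}\otimes H,\qquad\widehat F=1\otimes F .$$
Let $b\in B$ act by $\pi_1(b)$ on the summand $m=0$, and by $\varrho(b)$ on the first tensor factor of the other summands. Write $\hat p$ for the resulting action of $1\in B$. Let $S_\xi$ act by $u\mapsto\xi\otimes\hat pu$. The relations of $\mathcal T$ hold with unit $\hat p$, a projection of finite corank.

The commutator $[\widehat F,S_\xi]$ has finite rank, and $[\widehat F,b]=[F,\pi_1(b)]\oplus0$. So $(\widehat H,\widehat F)$ is a Fredholm module over $\mathcal T$, with finite rank commutators on a dense $*$-subalgebra. Its restriction to $B$ is the sum of $(\pi_1,H,F)$ and a degenerate module.

The composite $A\to B\to\mathcal T$ is a unital KK-equivalence, so some isomorphism $A\cong\mathcal T$ has the same KK-class. Under this isomorphism the module represents $x$. Finally, compress to $\hat p\widehat H$ and replace the compression of $\widehat F$ by its sign. Both changes have finite rank. ∎

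The passage to an unbounded operator uses a filtration, as in [Co2, V2].

**Theorem 4.2.** *Let $A$ be a unital Kirchberg algebra, let $x\in K^j(A)$, and let $0<\lambda_1\le\lambda_2\le\dots\to\infty$. The following are equivalent.*

1. *The class $x$ is represented by a spectral triple over a dense $*$-subalgebra with $\lambda_k(D)=\lambda_k+O(1)$.*
2. $\sup_k(\lambda_{2k}-\lambda_k)<\infty$.

*Proof.* (1)⇒(2). The algebra $A$ contains two isometries with orthogonal ranges. Approximate them by a row $a=(a_1,a_2)$ in the dense subalgebra. Having a bounded commutator with $D$ is stable under holomorphic functional calculus. So the entries of $a(a^*a)^{-1/2}$ satisfy the hypotheses of Lemma 1.1.

(2)⇒(1). Take $(H,F)$ from Proposition 4.1. Choose a self-adjoint set $\{a_1,a_2,\dots\}$ of elements with finite rank commutators that generates a dense subalgebra. Choose linearly independent vectors $v_1,v_2,\dots$, homogeneous if $j=0$, whose span is dense and contains the range of every $[F,a_i]$.

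Let $W_m$ be spanned by the vectors $F^lv_i$ with $i\le2^m$ and $l\in\{0,1,2\}$. Give the three letters $a_i$, $Fa_i$ and $F^2a_i$ the weight $i+2$. For a word $w$ in these letters, possibly empty, let $|w|$ be its total weight. Put
$$V_m=\sum_{|w|\le m}wW_{m-|w|}.$$
The sum of $2^{-\text{weight}}$ over all letters is $3/4$, so $\sum_w2^{-|w|}=4$. Therefore
$$2^m\le\dim V_m\le12\cdot2^m. \tag{4.1}$$
The spaces $V_m$ increase, have dense union, and are invariant under $F$ and the grading. They satisfy $a_iV_m\subset V_{m+i+2}$.

Let $N$ act on $V_m\ominus V_{m-1}$ as the scalar $\lambda_{2^m}$, and put $D=FN$. Each $a_i$ has only finitely many nonzero block diagonals, because $a_i^*$ is also among the generators. By (2), consecutive values $\lambda_{2^m}$ differ by a bounded amount. Hence $[N,a_i]$ is bounded.

The operator $[F,a_i]N$ is bounded as well, since the range of $[F,a_i^*]$ lies in some $V_m$. Thus
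$$[D,a_i]=[F,a_i]N+F[N,a_i]$$
is bounded. The sign of $D$ is $F$, so the triple represents $x$. Finally, (4.1), condition (2) and the finiteness of $\dim\ker F$ give $\lambda_k(D)=\lambda_k+O(1)$. ∎

## 5. Examples

### 5.1. Foliations

Consider a transversally oriented foliation of positive codimension on a closed manifold. Let $T$ be a complete transversal that is a finite disjoint union of open discs. Let $\mathcal G$ be the holonomy groupoid reduced to $T$.

**Corollary 5.1.** *The convolution algebra $C_c^\infty(\mathcal G)$ carries a Li-summable spectral triple whose restriction to $C_0(T)$ represents the signature class of $T$.*

*Proof.* Embed $T$ as an open subset of a finite disjoint union $M$ of spheres. A function supported in a bisection of $\mathcal G$ acts as an operator $U_\phi a$, where $\phi$ is the corresponding holonomy map. This defines a $*$-homomorphism $C_c^\infty(\mathcal G)\to\mathcal A_M$. Apply Theorems 3.2–3.4. ∎

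No transverse metric or conformal structure is required.

### 5.2. Boundaries of hyperbolic groups

Let $\Gamma$ be a non-elementary hyperbolic group. Equip $X=\partial\Gamma$ with a visual metric $d(x,y)\simeq e^{-\epsilon(x|y)}$ and a Patterson–Sullivan probability measure $\mu$, which is Ahlfors $\delta$-regular. Let $\Delta$ be the logarithmic Dirichlet Laplacian of $(X,d,\mu)$, and let $P$ be the projection onto the constants in $L^2(X,\mu)$.

We use three facts from [GM]:

- $P\Delta=0$;
- $e^{-t\Delta}$ is trace class for large $t$;
- a Lipschitz function $h$ preserves $\operatorname{Dom}\Delta$, and $[\Delta,h]$ has kernel $(h(x)-h(y))\,d(x,y)^{-\delta}$.

On $H=\ell^2(\Gamma,L^2(X,\mu))$, let $a\in C(X)$ act on the summand $g$ by multiplication with $a\circ g$. Let $\Gamma$ act by left translation of the summands. Emerson and Nica [EN] showed that $\bigoplus_g(2P-1)$ represents the boundary extension class. The following lift is modelled on the operators of [GoM, MS].

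**Proposition 5.2.** *The operator*
$$D=\bigoplus_{g\in\Gamma}\big((1+|g|)(2P-1)-\Delta\big)$$
*defines a Li-summable spectral triple over $\operatorname{Lip}(X)\rtimes_{\rm alg}\Gamma$ that represents the boundary extension class.*

*Proof.* The sign of $D$ is $\bigoplus(2P-1)$, and $|D|=\bigoplus(1+|g|+\Delta)$. This identifies the class and gives Li-summability. Commutators with $\Gamma$ are bounded because the word length is Lipschitz.

Let $a$ be Lipschitz, and put $h=a\circ g$ and $r=e^{-\epsilon|g|}$. Choose $z\in X$ with $(z|g^{-1})\ge|g|-C$, and put $w(x)=\max\{r,d(x,z)\}$. Changing the base point in the Gromov product gives, uniformly in $g$,
$$|h(x)-h(y)|\lesssim\frac{r\,d(x,y)}{w(x)w(y)}\le\frac r{w(x)}+\frac r{w(y)}\le2 .$$
With $c=\min\{2,\delta/2\}$, Ahlfors regularity yields
$$\|[P,h]\|^2\lesssim\int(r/w)^c\,d\mu\lesssim r^c .$$
So $(1+|g|)\|[P,h]\|$ is bounded.

For $[\Delta,h]$ we apply Schur's test with the weight $w^{-\delta/2}$. Fix $x$ and integrate the absolute value of the kernel against $w(y)^{-\delta/2}$ over three regions.

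- If $d(x,y)\le w(x)/2$, then $w(y)\simeq w(x)$ and the kernel is $O(w(x)^{-1}d(x,y)^{1-\delta})$.
- If $w(x)/2<d(x,y)\le4w(x)$, then the kernel is $O(w(x)^{-\delta})$ and $w(y)\le5w(x)$.
- If $d(x,y)>4w(x)$, then the kernel is $O(d(x,y)^{-\delta})$ and $w(y)\simeq d(x,y)$.

Each region contributes $O(w(x)^{-\delta/2})$. Thus $\|[\Delta,h]\|$ is bounded uniformly in $g$. ∎

### 5.3. A class that is not summable

For $n\ge100$, let $u_n,v_n\in M_n(\mathbb C)$ be Voiculescu's clock and shift unitaries [V1], so that $u_nv_n=e^{2\pi i/n}v_nu_n$. Let $A\subset\prod_nM_n(\mathbb C)$ be generated by $u=(u_n)$, $v=(v_n)$ and the ideal $I=\bigoplus_nM_n(\mathbb C)$. Then $A/I\cong C(\mathbb T^2)$, so $A$ is of type I.

**Theorem 5.3.** *Let $\Phi:[0,\infty)\to[0,\infty)$ be increasing. There is $x\in K^0(A)$ such that no spectral triple over a dense $*$-subalgebra of $A$ represents $x$ and satisfies*
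$$\mathcal N(\lambda):=\#\{k:\lambda_k(D)\le\lambda\}\le\Phi(\lambda)\quad\text{for all large }\lambda .$$

Taking $\Phi(\lambda)=e^{\lambda^3}$ gives Theorem C.

*Proof.* The generators of $K_1(C(\mathbb T^2))$ lift to the unitaries $u$ and $v$. Hence there is an exact sequence
$$0\to K_0(I)\to K_0(A)\to\mathbb Z^2\to0,$$
and it splits. Choose increasing integers $m_n>\Phi(2^n)$. By the universal coefficient theorem [RS], some $x\in K^0(A)$ pairs to $m_n$ with a minimal projection of the $n$-th block, for every $n$. Suppose that $(\mathcal A,H,D)$ represents $x$ and satisfies the stated bound.

*Step 1: a commutator that cannot be too small.* Choose $u',v'\in\mathcal A$ within $1/100$ of $u,v$. We use the winding number of Exel and Loring [EL].

Along the linear path from $(u_n,v_n)$ to $(u_n',v_n')$, the multiplicative commutator $w$ satisfies $\|w-1\|\le1/2$ and $\det w=1$. So $\operatorname{Tr}\log w$ takes values in $2\pi i\mathbb Z$ and is constant, equal to $2\pi i$. At the end of the path we get $2\pi\le2n\|w-1\|$, and hence $\|[u_n',v_n']\|\ge1/n$.

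Therefore $h=[u',v']^*[u',v']$ lies in $\mathcal A\cap I$, and its blocks satisfy
$$\|h_n\|\ge n^{-2}. \tag{5.1}$$

*Step 2: the spectral gaps of $h$ are small.* Let $s_1>s_2>\dots\to0$ be the distinct positive eigenvalues of $h$. Let $q_k\in I$ be the spectral projection of $h$ for $s_1,\dots,s_k$, and let $n(k)$ be the largest block in which $q_k$ is nonzero. Then $n(k)$ is nondecreasing, and counting ranks gives $k\le n(k)^2$. Since all $m_n$ are positive,
$$\langle x,[q_k]\rangle\ge m_{n(k)} .$$

Apply Lemma 1.2(2) to a smooth step function that passes from $0$ to $1$ between $s_{k+1}$ and $s_k$. This gives
$$\|[D,q_k]\|\le\frac C{s_k-s_{k+1}} .$$
A vector $\xi\in q_kH$ in the kernel of $q_kDq_k$ satisfies $D\xi=(1-q_k)[D,q_k]\xi$. By the min-max principle, this kernel has dimension at most $\mathcal N(\|[D,q_k]\|)$. For large $k$ we conclude that
$$\Phi(2^{n(k)})<m_{n(k)}\le\langle x,[q_k]\rangle\le\Phi\big(C/(s_k-s_{k+1})\big).$$
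Thus $s_k-s_{k+1}\le C\,2^{-n(k)}$.

*Step 3: the contradiction.* At most $n^2$ indices $j$ have $n(j)=n$. Summing the gaps gives
$$s_k\le C\sum_{n\ge n(k)}n^22^{-n}.$$
On the other hand, $q_k$ vanishes in block $n(k)+1$, so (5.1) gives
$$s_k>\|h_{n(k)+1}\|\ge(n(k)+1)^{-2}.$$
These bounds are incompatible as $k\to\infty$. ∎

**Remark 5.4.** The algebra $A$ is quasidiagonal and has a faithful trace, so the obstruction in Theorem 5.3 is not the tracial one of [Co2]. Nor does it depend only on the KK-class: $A$ is KK-equivalent to a Kirchberg algebra, over which every class is Li-summable by Theorem 4.2.
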